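\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\dist}{{\rm dist}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\id}{{\rm id}}
\renewcommand{\Re}{{\rm Re}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}

\title{Entropy for hyperbolic foliations: finiteness in any dimension and exact value in the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a holomorphic foliation with hyperbolic leaves and non-degenerate singularities, on a compact complex manifold of any dimension, has finite hyperbolic entropy. This settles a conjecture of Dinh, Nguy\^en and Sibony. On a surface, the entropy is at most 4. It is exactly 4 for every foliation of degree at least 2 on $\P^2$ with non-degenerate singularities. For compact smooth laminations, we bound the entropy and the H\"older exponent of the Poincar\'e metric in terms of the growth of holonomy.
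\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37F75, 32M25, 37B40.

\bigskip
\noindent
{\bf Notation.} The Poincar\'e metric, of curvature $-1$, on the unit disc $\D$ or on a leaf is written $\omega_P$, with norm $|\cdot|_P$ and distance $\dist_P$. We put $r(\xi):=\dist_P(0,\xi)$, so that $1-|\xi|\simeq e^{-r(\xi)}$. The Poincar\'e disc of center $\xi$ and radius $R$ is $\D(\xi,R)$, and $\D_R:=\D(0,R)$. The leaf of $x$ is $L_x$, and $\phi_x:\D\to L_x$ is a universal covering map sending $0$ to $x$. The letters $c,C$ stand for small and large positive constants which may change from line to line. The signs $\lesssim$ and $\simeq$ hide such constants.

\section{Introduction}

Our aim is to bound, and in the projective plane to compute, the hyperbolic entropy of a singular holomorphic foliation by curves. This invariant is due to Dinh, Nguy\^en and Sibony \cite{DNS1}. Let $X$ be a compact metric space, laminated by hyperbolic Riemann surfaces outside a singular set $E$. For $x,y\in X\setminus E$, put
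$$\dist_R(x,y):=\inf_{\theta\in\R}\sup_{\xi\in\D_R}\dist_X\big(\phi_x(\xi),\phi_y(e^{i\theta}\xi)\big).$$
A set is {\it $(R,\epsilon)$-separated} if $\dist_R(x,y)>\epsilon$ for any two of its points. If $M(R,\epsilon)$ is the largest cardinality of such a set, the {\it entropy} of the lamination $\Lc$ is
$$h(\Lc):=\sup_{\epsilon>0}\limsup_{R\to\infty}\frac1R\log M(R,\epsilon).$$

The main results of \cite{DNS1} concern compact smooth laminations without singularities: the entropy is finite and at least 2, and the Poincar\'e metric is H\"older continuous. The basic examples, however, are singular. A generic foliation of degree at least 2 on $\P^k$ has non-degenerate singularities, and the leaves are then hyperbolic by Glutsyuk \cite{Glutsyuk} and Lins Neto \cite{Neto}.

In \cite{DNS2}, Dinh, Nguy\^en and Sibony proved that the entropy is finite for Brody hyperbolic foliations with linearizable singularities on compact {\it surfaces}. They conjectured the same in any dimension. Bacher \cite{Bacher2} extended their theorem to non-degenerate singularities, still on surfaces. He also proved the lower bound 2 in the singular case \cite{Bacher3}, and computed the entropy of certain suspensions \cite{Bacher4}. To our knowledge, no numerical upper bound, and no lower bound other than 2, was known on $\P^2$.

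We prove the conjecture in Section \ref{s_finite}: {\it the entropy is finite in any dimension when the singularities are non-degenerate}, linearizable or not (Theorem \ref{th_finite}). Up to time $R$, leaves have to be followed with a precision $\exp(-e^{CR})$. We show that, at this precision, holonomy is given by $e^{CR}$ polynomial maps of degree $e^{CR}$, and we then count sign conditions. The use of polynomial approximation in entropy estimates goes back to Yomdin \cite{Yomdin}.

In Sections \ref{s_upper} and \ref{s_lower}, we obtain the optimal bound on surfaces: {\it one always has $h(\Lc)\leq 4$, and equality holds on $\P^2$} (Theorems \ref{th_upper} and \ref{th_lower}). The upper bound comes from an area estimate for holonomy, like the classical one for Poincar\'e series. For the lower bound, we show that $h(\Lc)<4$ forces the uniformizing projective structures of the leaves to vary holomorphically. Obstructions to such a holomorphic variation were found by Deroin and Guillot \cite{DG}; we prove directly the one we need. The exact value in higher dimension and the case of degenerate singularities remain open.

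All these results use a comparison of covering maps, given in Section \ref{s_compare}. As in \cite{DNS1}, we project a leaf onto a nearby one and correct the projection with Beltrami's equation. The new point is an estimate with no loss in the exponent. It also sharpens the two main theorems of \cite{DNS1} in their original setting (Theorem \ref{th_lamination}).

\section{Poincar\'e metric near singular points}\label{s_poincare}

In this section and in Sections \ref{s_finite}--\ref{s_lower}, $(X,\Lc,E)$ is a holomorphic foliation by curves on a compact Hermitian manifold $(X,\omega)$ of dimension $k\geq2$. Its leaves, which lie in $X\setminus E$, are assumed to be hyperbolic. Its singular points are assumed to be {\it non-degenerate}: near each of them, the foliation is generated by a holomorphic vector field with invertible linear part. So $E$ is finite, possibly empty. We fix generators $v$ on the charts of a finite atlas and denote their flows by $\Phi^t$.

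Choose on $X\setminus E$ a smooth function $\ell\geq1$ and a Hermitian metric $\omega_*$, with norm $|\cdot|_*$ and distance $\dist_*$, such that in coordinates centered at each singular point
$$\ell(z)=-\log\|z\|\quad\mbox{and}\quad |w|_*=\|w\|/\|z\|\quad\mbox{for } w\in T_zX .$$
Then $|v|_*\simeq1$ and $\ell$ is Lipschitz for $\dist_*$. Hence $\Phi^t(p)$ is defined for $|t|\leq c\,\ell(p)$, and $\ell\simeq\ell(p)$ on this piece of orbit.

The next estimate is known for Brody hyperbolic foliations, i.e. when $\omega\lesssim\omega_P$ on leaves \cite{CMLN,DNS2,Bacher1}. We give a short proof which does not assume this property.

\begin{lemma}\label{l_metric}
We have $\omega_*\simeq\ell^2\omega_P$ on leaves. In particular, $\omega\lesssim\omega_P$ on leaves, and $\log\ell$ is Lipschitz along leaves for $\dist_P$.
\end{lemma}
\begin{proof}
Schwarz's lemma applied to the flow gives $\ell^2\omega_P\lesssim\omega_*$. Suppose that the reverse inequality fails. Brody's reparametrization then gives holomorphic maps $f_n$, from discs exhausting $\C$ into leaves, whose derivatives for the metric $\ell^{-2}\omega_*$ have norm 1 at 0 and at most 2 everywhere. The function $\log\ell$ is proper and Lipschitz for this metric. If $T_n:=\ell(f_n(0))$ had a bounded subsequence, a limit of $f_n$ would be a non-constant entire curve in a leaf. So $T_n\to\infty$.

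On any given disc, $f_n$ therefore has values near a singular point for $n$ large. The functions $T_n^{-1}\ell\circ f_n$ are positive, superharmonic and locally uniformly Lipschitz. By Liouville's theorem, they tend to 1 locally uniformly. Write $f_n'=T_ng_n'\,v(f_n)$ with $g_n(0)=0$. The $g_n$ are locally uniformly bounded and $|g_n'(0)|\simeq1$, so they have inverse branches from a fixed disc into $\D$. It follows that $\ell(\Phi^t(f_n(0)))=(1+o(1))T_n$ for $|t|\leq cT_n$.

On the other hand, for a large constant $t_0$ and all small $z$, Cauchy's inequality gives $\max_{|t|\leq t_0}\|\Phi^t(z)\|\geq t_0\|v(z)\|\geq e\|z\|$. Iterating, we can decrease $\ell$ by the integer part of $cT_n/t_0$ in time $cT_n$. This is a contradiction.
\end{proof}

Let $p=\phi_x(\xi)$. We call {\it time chart at $\xi$} the map $G:\{|t|\leq c\,\ell(p)\}\to\D$ such that $G(0)=\xi$ and $\phi_x(G(t))=\Phi^t(p)$. By the lemma, $|G'|_P\simeq1/\ell(p)$. So, by Cauchy's estimates, if $c$ is small enough then $G$ is injective and its image contains $\D(\xi,3\rho)$. Here $\rho>0$ is a constant depending on $c$.

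\begin{lemma}\label{l_depth}
Let $x$ be a point of $X\setminus E$.
\begin{enumerate}
\item[(i)] Given $\epsilon>0$, if $R$ is large enough and $\ell(x)>R^2e^R$, then $\phi_x(\D_R)$ lies within distance $\epsilon$ of one singular point.
\item[(ii)] For a dense set of $\zeta\in\partial\D$, there is a path in $\D$, starting at $0$ and converging to $\zeta$, on which $\ell\circ\phi_x$ is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
If a function $u$ has Poincar\'e Laplacian at most $\kappa$ on $\D(\xi,T)$, its mean on the boundary circle is at most $u(\xi)+\kappa\int_0^T\tanh(s/2)ds$. We use this fact twice.

(i) The function $-\ell$ is plurisubharmonic near $E$, so the leafwise Laplacian of $\ell$ is bounded above. Let $p\in\phi_x(\D_R)$, and write $x=\phi_p(\xi)$ with $r(\xi)<R$. The mean of $\ell\circ\phi_p$ on the circle of center 0 through $\xi$ is at most $\ell(p)+CR$. Moreover, $\ell\circ\phi_p\simeq\ell(x)$ on a proportion $\gtrsim e^{-R}$ of this circle. Thus $\ell(x)\lesssim e^R(\ell(p)+R)$, which gives $\ell(p)\gtrsim R^2$.

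(ii) Put $u:=\log\ell\circ\phi_x$ and fix $T$ large. We claim that for each $\xi$ there is $\xi'\in\partial\D(\xi,T)$ with $r(\xi')\geq r(\xi)+1$ and $u(\xi')\leq\max(u(\xi),C)$. Since $u$ is Lipschitz, we can assume that $\phi_x(\D(\xi,T))$ lies near a singular point. There, $u=-\log|v|_P+O(1)$ and $-\log|v|_P$ has Laplacian $-1$. So the mean of $u-u(\xi)$ on the circle is at most $-T+O(1)$. By the hyperbolic law of cosines, the points with $r(\xi')<r(\xi)+1$ form a proportion of the circle which tends to 0 as $T\to\infty$, uniformly in $\xi$. They contribute $o(T)$ to the mean, and the claim follows.

Starting from any $\xi_1$ and iterating, we get a broken geodesic of Euclidean length $\lesssim1-|\xi_1|$ which converges to a point of $\partial\D$, and on which $u$ is bounded. It remains to join 0 to $\xi_1$.
\end{proof}

\section{Comparison of covering maps}\label{s_compare}

In this section, we only use the following two properties.
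\begin{enumerate}
\item[(P1)] Each $p\in X\setminus E$ is the center of a flow box $\D\times\T_p$. In these boxes, $\omega_*$ is uniformly equivalent to the Euclidean metric, its derivatives of each order are uniformly bounded, and $\ell\simeq\ell(p)$.
\item[(P2)] We have $\omega\lesssim\omega_*$. On leaves, $\omega_*\simeq\ell^2\omega_P$ and $\omega\lesssim\omega_P$.
\end{enumerate}
For our foliations, (P1) holds because homotheties preserve $\omega_*$ near a singular point, and the rescaled fields $v(\epsilon z)/\epsilon$ converge to the linear part of $v$. Both properties also hold for a compact smooth lamination by hyperbolic Riemann surfaces, embedded in $\R^N$ as in \cite{DNS1}, with $\ell=1$ and with the Euclidean metric in place of $\omega$ and $\omega_*$.

By (P1), there is $\epsilon_0>0$ with the following property. If $\dist_*(p,q)\leq\epsilon_0$, the nearest-point projection from the plaque of $p$ to the plaque of $q$ is defined on a disc of fixed size around $p$. In the box, it is $O(\dist_*(p,q))$-close to the identity in $\Cc^1$-norm.

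Let $\phi$ and $\psi$ be continuous maps from a connected space into leaves. We call $\psi$ a {\it shadow} of $\phi$ if the {\it error} $\dist_*(\phi,\psi)$ is everywhere less than $\epsilon_0$. The shadow is {\it normal} if $\psi(\xi)$ is the projection of $\phi(\xi)$ to the plaque of $\psi(\xi)$. Any shadow can be normalized without increasing the error. Two normal shadows of $\phi$ which agree at one point are equal, because they agree on an open and closed set.

We first state what the method gives for laminations. As in \cite{DNS1}, $\eta(x)$ is the norm of $D\phi_x(0)$ for a smooth Hermitian metric on leaves. We say that holonomy has {\it growth rate at most $\chi$} if, whenever $\dist_X(x,y)\leq ce^{-\chi R}$, the map $\phi_x$ has on each radius of $\overline\D_R$ a shadow starting at $y$ with error $\lesssim e^{\chi r(\xi)}\dist_X(x,y)$. Such a $\chi$ exists, since crossing a flow box multiplies the error by a bounded factor.

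\begin{theorem}\label{th_lamination}
Consider a compact smooth lamination by hyperbolic Riemann surfaces. Assume that its transversals have upper box dimension at most $d$ and that holonomy has growth rate at most $\chi$. Then
$$h(\Lc)\leq2+d\max(1,\chi).$$
The function $\eta$ is Lipschitz if $\chi<1$. If $\chi\geq1$, it is H\"older continuous with every exponent less than $1/\chi$.
\end{theorem}

Fix $0<a<1<b$ with $ab<1$, and $0<\alpha<1-a$. For $\delta>0$ small, put $R_\delta:=b\log(1/\delta)$. We say that $y$ {\it $\delta$-follows} $x$ if $\dist_*(x,y)\leq\delta$ and if, on each radius of $\overline\D_{R_\delta}$, the map $\phi_x$ has a shadow starting in the plaque of $y$ with error at most $\delta e^{ar(\xi)}$.

This error is at most $\delta^{1-ab}$. The normalized shadow along a radius extends to a neighbourhood of that radius, using the same chain of plaques. By uniqueness, these shadows fit together into a smooth normal shadow $\psi:\overline\D_{R_\delta}\to L_y$.

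\begin{proposition}\label{p_compare}
Assume that $\delta$ is small enough and that $y$ $\delta$-follows $x$. Then we can choose $\phi_y$ and write $\psi=\phi_y\circ\tau$ so that, uniformly on $\overline\D_{R_\delta}$,
$$\tau=F+o(\delta)\quad\mbox{and}\quad r\circ\tau=r+O(1),$$
where $F$ is a homeomorphism of $\overline\D$ with $\|F-\id\|_{\Cc^\alpha(\overline\D)}\lesssim\delta$. Moreover,
$$\dist_R(x,y)\lesssim\delta e^R\quad\mbox{for all } R>0.$$
\end{proposition}

We use two classical facts \cite[Chapters III and V]{Ahlfors}. By Mori's theorem, a $K$-quasiconformal homeomorphism $f$ of $\D$ fixing 0 satisfies $|f(z)-f(z')|\leq16|z-z'|^{1/K}$. Next, let $f$ be the quasiconformal homeomorphism of $\C$ fixing 0 and 1 with Beltrami coefficient $\mu$. Then $\partial f\to1$ in $L^s_{loc}$ as $\|\mu\|_\infty\to0$, for each $s<\infty$.

\begin{lemma}\label{l_beltrami}
Let $f$ be a quasiconformal homeomorphism of $\overline\D$ fixing $0$ and $1$. Assume that its Beltrami coefficient satisfies $|\mu(\xi)|\leq\delta(1-|\xi|)^{-a}$, and that $\|\mu\|_\infty$ is less than a small constant. Then $\|f-\id\|_{\Cc^\alpha(\overline\D)}\lesssim\delta$.
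\end{lemma}
\begin{proof}
Extend $f$ to $\C$ by reflection. Then $|\mu(\zeta)|\lesssim\delta\big|1-|\zeta|\big|^{-a}$ on $2\D$, and $|\mu|\lesssim\delta$ elsewhere. By Mori's theorem for $f^{-1}$, we have $|f(\zeta)|\lesssim|\zeta|^{3/2}$ for $|\zeta|\geq1$. Apply the Cauchy--Pompeiu formula to $f-\id$ at $z$, 0 and 1, on discs of radius tending to infinity. For $z\in\overline\D$, we get
$$f(z)-z=-\frac1\pi\int_\C\mu\,\partial f\,\Big(\frac1{\zeta-z}-\frac z{\zeta-1}+\frac{z-1}\zeta\Big)dA(\zeta).$$
The boundary terms disappear since the kernel is $O(|\zeta|^{-3})$. The same bound holds for its derivative in $z$.

On the ring $2^j\leq|\zeta|\leq2^{j+1}$, the integral of $|\partial f|^2$ is comparable to the area of the image, which is $O(2^{3j})$. By the Cauchy--Schwarz inequality, this ring contributes $O(\delta2^{-j/2})$ to the $\Cc^1$-norm for $j\geq1$.

On $2\D$, we use
$$\Big|\frac1{\zeta-z}-\frac1{\zeta-z'}\Big|\lesssim|z-z'|^\alpha\big(|\zeta-z|^{-1-\alpha}+|\zeta-z'|^{-1-\alpha}\big).$$
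Choose $s'>1$ with $s'(1+a+\alpha)<2$. The functions $\big|1-|\zeta|\big|^{-a}|\zeta-z|^{-1-\alpha}$ are bounded in $L^{s'}(2\D)$ uniformly in $z$, and $\partial f$ is bounded in the dual space. We conclude by H\"older's inequality.
\end{proof}

\noindent
{\bf Proof of Proposition \ref{p_compare}.}
Let $\phi$ be a universal covering map of $L_y$ with $\phi(0)=\psi(0)$, and write $\psi=\phi\circ\tau_0$ with $\tau_0(0)=0$. By (P1) and (P2), $\tau_0$ is locally bi-Lipschitz for the Poincar\'e metric, with a uniform constant. Its Beltrami coefficient is $O(\delta e^{ar})$. Extend this coefficient by 0 to $\D$, and let $f$ be the corresponding map in Lemma \ref{l_beltrami}. It is $K$-quasiconformal with $K-1\lesssim\delta^{1-ab}\ll1/R_\delta$. Mori's theorem for $f$ and $f^{-1}$ then gives $r\circ f=r+O(1)$ on $\overline\D_{R_\delta}$. Choose $S=R_\delta-O(1)$ with $\overline\D_S\subset f(\D_{R_\delta-1})$. The map $g:=\tau_0\circ f^{-1}$ is holomorphic near $\overline\D_S$. We show that it is close to a rotation.

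For $\xi\in\D_{R_\delta-1}$, path lifting gives an inverse branch of $\tau_0$ on $\D(\tau_0(\xi),c)$ which sends the center to $\xi$. Composing with $f$, we get an inverse branch of $g$ with values in $\D$. By Schwarz's lemma, $g^*\omega_P\gtrsim\omega_P$ on $\overline\D_S$.

Let $\omega'$ be the Poincar\'e metric of $(1+Ce^{-S})\D$. For $C$ large, $g^*\omega_P\geq\omega'$ on $\partial\D_S$. Both metrics have curvature $-1$, so this inequality holds on $\D_S$ by the maximum principle. Hence $\partial\D_S$ is at distance at least $S-O(1)$ from 0 for $g^*\omega_P$. By path lifting again, $g$ has an inverse branch fixing 0 on a disc of radius $S-O(1)$.

Schwarz's lemma, applied to $g$ and to this branch, shows that $\log|g(\zeta)/\zeta|=O(e^{-S})$ on a disc $\D_{S'}$ with $S'=S-O(1)$. On $\D_{S'-1}$, the gradient of this harmonic function is $\lesssim e^{-S}/(1-|\zeta|)$. So its conjugate varies there by $O(Se^{-S})$. After composing $\phi$ with a rotation, we obtain on $\D_{R_\delta-C}$
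$$|\tau_0-f|\lesssim R_\delta\,\delta^b=o(\delta)\quad\mbox{and}\quad r\circ\tau_0=r+O(1).$$
These estimates extend to $\overline\D_{R_\delta}$, since $\tau_0$ and $f$ send segments of bounded Poincar\'e length to sets of bounded Poincar\'e diameter.

We have $y=\phi(\xi_0)$ with $|\xi_0|\lesssim\delta$. Put $M(\xi):=(\xi-\xi_0)/(1-\overline\xi_0\xi)$, so that $\|M-\id\|_{\Cc^1}\lesssim\delta$. The maps $\phi_y:=\phi\circ M^{-1}$, $\tau:=M\circ\tau_0$ and $F:=M\circ f$ have the required properties.

For the last assertion, we can assume $\delta e^R\leq1$. On $\D_R$, we have $\dist_X(\phi_x,\psi)\lesssim\delta e^R$ and $\dist_P(\tau(\xi),\xi)\lesssim\delta e^R$. The result follows from $\omega\lesssim\omega_P$.
\hfill$\square$

\bigskip

Using an automorphism such as $M$, we also see that for points of the same leaf
\begin{equation}\label{e_leaf}
\dist_R(x,y)\lesssim e^R\dist_P(x,y).
\end{equation}

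\noindent
{\bf End of the proof of Theorem \ref{th_lamination}.}
If $\chi<1$, take $a\geq\chi$ and $\beta:=1$. Otherwise, put $\beta:=1+b(\chi-a)$, which tends to $\chi$ when $a$ and $b$ tend to 1. In both cases, $y$ $\delta$-follows $x$ as soon as $\dist_X(x,y)\leq c\delta^\beta$. Then $\dist_1(x,y)\lesssim\delta$, and Cauchy's formula in a flow box gives $|\eta(x)-\eta(y)|\lesssim\delta$. So $\eta$ is H\"older continuous with exponent $1/\beta$.

In each box of a finite atlas, take the product of a $\delta$-net of the plaque with a $c\delta^\beta$-net of the transversal. By Proposition \ref{p_compare} and \eqref{e_leaf}, we get an $O(\delta e^R)$-net for $\dist_R$. The choice $\delta=c\epsilon e^{-R}$ yields $h(\Lc)\leq2+d\beta$.
\hfill$\square$

\bigskip

From now on, $a=2/3$ and $b=5/4$.

\section{Finiteness of entropy in any dimension}\label{s_finite}

This section is devoted to the following result.

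\begin{theorem}\label{th_finite}
Let $(X,\Lc,E)$ be a holomorphic foliation by curves on a compact complex manifold of any dimension. If the leaves are hyperbolic and the singularities are non-degenerate, then $h(\Lc)$ is finite. This applies to every foliation of degree at least $2$ on $\P^k$ with non-degenerate singularities.
\end{theorem}

We use the bound of Warren and Pollack--Roy \cite{Warren,PR}: the signs, in $\{-,0,+\}$, of $N$ real polynomials of degree at most $D$ on $\R^n$ form at most $(C_nND)^n$ distinct patterns.

Let $\Delta(T)$ be the closed polydisc of center 0 and radius $e^{-T}$ in $\C^k$. For $D\geq1$, let $\Pc(D)$ be the set of polynomials on $\C^k$ of degree at most $D$ such that the moduli of the coefficients have sum at most $e^D$. The point of the next lemma is that the factor 11 does not depend on $T$.

\begin{lemma}\label{l_taylor}
Let $T\geq4\log k$ and let $F:\Delta(2T)\to\Delta(0)$ be holomorphic. For every $P\in\Pc(D)$, there is $Q\in\Pc(11D)$ such that $|P\circ F-Q|\leq e^{-D}$ on $\Delta(3T)$.
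\end{lemma}
\begin{proof}
We have $|P\circ F|\leq e^D$, and there are at most $k^n\leq e^{Tn/4}$ monomials of degree $n$. So the moduli of the Taylor coefficients of degree $n$ of $P\circ F$ have sum at most $e^De^{9Tn/4}$. Let $Q$ consist of the terms with $n\leq4D/T$. The moduli of its coefficients have sum at most $2e^{10D}\leq e^{11D}$. On $\Delta(3T)$, the remainder is at most
$$\sum_{n>4D/T}e^De^{-3Tn/4}\leq e^{-D}\sum_{n\geq1}e^{-Tn/4}\leq e^{-D}.\qedhere$$
\end{proof}

For each $p\in X$, choose coordinates $z_p$ centered at $p$, whose range contains $\Delta(0)$, and a generator of the foliation on this chart. We take them all to be translates of finitely many charts. Put $U_p(T):=z_p^{-1}(\Delta(T))$. Fix $T_*\geq4\log k$ so large that $U_p(T_*)\subset U_q(0)$ whenever $U_p(T_*)$ meets $U_q(T_*)$.

Cover $X$ by finitely many sets $U_p(4T_*)$. We call {\it cells} the corresponding pairs $(p,T_*)$, together with the pairs $(p,2^jT_*)$ for $p\in E$ and $j\geq0$. To each $x\in X\setminus E$ we attach a cell $A(x)=(p,T)$ such that $x\in U_p(4T)$, with $T$ as large as possible. Thus $T\simeq\ell(x)$.

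Fix $c_0>0$ small. For every cell $A=(p,T)$ and $|t|\leq c_0T$, the flow $\Phi_A^t$ of the chosen generator maps $U_p(2T)$ into $U_p(T)$. This follows from Gronwall's lemma when $p\in E$, and there are only finitely many other cells. We define the time charts $G$ using these flows, for $|t|\leq c_0T$, and we let $\rho$ be the associated constant. Since $|G'|_P\simeq1/T$, there is a fixed finite set $\Sigma\subset c_0\D$ such that each point of the image of $G$ is at distance less than $\rho$ from $G(T\Sigma)$.

Let $R$ be large, and put $\delta:=e^{-2R}$ and $Y:=\{\ell\leq R^2e^R\}$. A {\it word} is a sequence
$$w=(A_0,t_0,\ldots,A_n,t_n),\qquad n\leq R_\delta/\rho,$$
where $A_j=(p_j,T_j)$ is a cell, $t_j\in T_j\Sigma$ for $j<n$, and $t_n\in\delta^2(\Z+i\Z)$ with $|t_n|\leq c_0T_n$. Given $x$, put
$$x_0:=x,\qquad x_{j+1}:=\Phi_{A_j}^{t_j}(x_j),\qquad w(x):=x_{n+1}.$$
We say that $w$ is {\it defined at $x$} if $x_j\in U_{p_j}(3T_j)$ for all $j\leq n$. It is {\it a word of $x$} if $A_j=A(x_j)$ for all $j\leq n$.

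Let $W$ be the set of words of points of $Y$. In such a word, $\dist_P(x_j,x_{j+1})\lesssim1$, so $T_{j+1}\simeq T_j$ by Lemma \ref{l_metric}. Hence there are boundedly many choices for $(t_j,A_{j+1})$ once $A_j$ is given, and all the $x_j$ lie in a set $\{\ell\leq e^{CR}\}$. It follows that $\#W\leq e^{O(R)}$. Choose a $\delta^2$-net $Z$ of $\{\ell\leq e^{CR}\}$ for $\dist_*$. As the ends of $X\setminus E$ are cylinders for $\omega_*$, we can take $\#Z\leq e^{O(R)}$. Finally, choose $D=e^{O(R)}$ such that $e^{-D}\leq\delta^2e^{-\ell}$ on $Z$.

\begin{lemma}\label{l_word}
For each $w\in W$, there is a polynomial map $Q_w:\C^k\to\C^k$ of degree $e^{O(R)}$ such that, wherever $w$ is defined,
$$\big\|z_{p_n}(w(x))-Q_w(z_{p_0}(x))\big\|\lesssim e^{-D}.$$
\end{lemma}
\begin{proof}
Put $p_{n+1}:=p_n$ and $F_j:=z_{p_{j+1}}\circ\Phi_{A_j}^{t_j}\circ z_{p_j}^{-1}$. Since $w$ is defined at some point, $U_{p_j}(T_*)$ meets $U_{p_{j+1}}(T_*)$. So $F_j$ maps $\Delta(2T_j)$ into $\Delta(0)$. Start from a coordinate function, which belongs to $\Pc(D)$, and apply Lemma \ref{l_taylor} successively to $F_n,\ldots,F_0$. The final degree is at most $11^{n+1}D$. At a point where $w$ is defined, the total error is at most $e^{-D}+e^{-11D}+\cdots$.
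\end{proof}

For $w\in W$ and for $q\in Z$ in the chart of $p_n$, consider the real polynomial
$$P_{w,q}(z):=\|Q_w(z)-z_{p_n}(q)\|^2-\delta^3e^{-2\ell(q)}.$$
Recall that $\omega_*\simeq e^{2\ell}\omega$. So, when $w$ is defined at $x$, Lemma \ref{l_word} gives
\begin{equation}\label{e_sign}
\dist_*(w(x),q)\leq\delta^2\ \Rightarrow\ P_{w,q}(z_{p_0}(x))<0\ \Rightarrow\ \dist_*(w(x),q)\lesssim\delta^{3/2}.
\end{equation}
Two points $x,y\in Y$ are {\it equivalent} if $A(x)=A(y)$ and if each $P_{w,q}$, with $w$ starting from this cell, has the same sign at $z_{p_0}(x)$ and at $z_{p_0}(y)$. There are $O(R)$ initial cells. By the bound on sign patterns, there are $e^{O(R)}$ equivalence classes.

\begin{lemma}\label{l_class}
If $x$ and $y$ are equivalent, then $y$ $\delta$-follows $x$.
\end{lemma}
\begin{proof}
We first show, by induction on $n$, that each word of $x$ is defined at $y$ and satisfies
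\begin{equation}\label{e_close}
\dist_*\big(\Phi^t_{A_n}(x_n),\Phi^t_{A_n}(y_n)\big)\lesssim\delta^{3/2}\quad\mbox{for}\quad|t|\leq c_0T_n .
\end{equation}
A word of $x$ with $n=0$ is defined at $y$, because $A(x)=A(y)$. Suppose that a word $w$ of $x$ is defined at $y$. This remains true for all choices of $t_n$. Applying \eqref{e_sign} to a point $q\in Z$ nearest to $w(x)$, we get \eqref{e_close} for $t$ in the lattice $\delta^2(\Z+i\Z)$. It follows for all $t$, since $|v|_*\simeq1$. The constant comes from \eqref{e_sign} and does not depend on $n$. Now consider a word of $x$ with one more cell. By \eqref{e_close}, $y_{n+1}$ is very close for $\dist_*$ to $x_{n+1}\in U_{p_{n+1}}(4T_{n+1})$, so it lies in $U_{p_{n+1}}(3T_{n+1})$. This completes the induction.

Let $\gamma$ be a radius of $\overline\D_{R_\delta}$, parametrized by arc length. Put $\xi_0:=0$. Suppose that $\xi_j\in\D(\gamma(j\rho),\rho)$ is constructed. Let $A_j$ be the cell of $x_j:=\phi_x(\xi_j)$ and $G_j$ the time chart at $\xi_j$. We can choose $t_j\in T_j\Sigma$ such that $\xi_{j+1}:=G_j(t_j)$ lies in $\D(\gamma((j+1)\rho),\rho)$. This produces words of $x$.

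By \eqref{e_close}, the map $G_j(t)\mapsto\Phi^t_{A_j}(y_j)$ is a shadow of $\phi_x$ on $\D(\xi_j,3\rho)$, with error at most $\delta$. Two consecutive shadows take the same value $y_{j+1}$ at $\xi_{j+1}$. So their normalizations agree on the intersection of their domains, which is connected. Together, they give the required shadow along $\gamma$.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{th_finite}.}
By Lemma \ref{l_class} and Proposition \ref{p_compare}, equivalent points satisfy $\dist_R(x,y)\lesssim e^{-R}$. Fix $\epsilon>0$. For $R$ large, an $(R,\epsilon)$-separated set has at most one point in each class. By Lemma \ref{l_depth}(i), it has at most $\#E$ points outside $Y$. So $M(R,\epsilon)\leq e^{CR}$, with $C$ independent of $\epsilon$.
\hfill$\square$

\section{Entropy of foliations on surfaces}\label{s_upper}

We now take $k=2$ and prove a bound which does not depend on the foliation.

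\begin{theorem}\label{th_upper}
Let $(X,\Lc,E)$ be a holomorphic foliation on a compact complex surface, with hyperbolic leaves and non-degenerate singularities. Then $h(\Lc)\leq4$.
\end{theorem}

We first adapt $\omega_*$ to the linear part $B$ of $v$ at each singular point. Choose coordinates in which $B$ is in Jordan form. If $B$ is diagonal, let $\|\cdot\|_z$ be the Euclidean norm. If $Bz=(\lambda z_1+z_2,\lambda z_2)$, define $\ell'(z)>0$ and $\|\cdot\|_z$ by
$$|z_1|^2+\ell'^2|z_2|^2=e^{-2\ell'}\quad\mbox{and}\quad\|w\|_z^2:=|w_1|^2+\ell'(z)^2|w_2|^2 .$$
Then $\ell'=\ell+O(\log\ell)$. From now on, $|w|_*:=\|w\|_z/\|z\|_z$ near $E$.

Only the second case needs a comment. Near a point where $\ell'=T$, use the coordinates $Z:=e^T(z_1,Tz_2)$. The function $u:=\ell'-T$ solves $|Z_1|^2+(1+u/T)^2|Z_2|^2=e^{-2u}$. So, as $T\to\infty$, the metric tends to $\|dZ\|/\|Z\|$ and $v$ tends to $\lambda Z$, smoothly on compact subsets of $\C^2\setminus\{0\}$. Hence $|v|_*\simeq1$, and (P1), (P2) still hold. In both cases, the volume for $\omega_*$ satisfies
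\begin{equation}\label{e_volume}
\vol_*\{\ell\leq T\}\lesssim T.
\end{equation}

The metric $\omega_*$ induces a metric on the normal line bundle of the foliation. Let $J_x(\xi)$ be the norm of the linear holonomy along $\phi_x([0,\xi])$, and define
$$\sigma_\delta(x):=\max_{\overline\D_{R_\delta}}e^{-2r/3}J_x\quad\mbox{and}\quad\sigma(x):=\sup_\D e^{-2r/3}J_x\in[1,\infty].$$
We will see that $\sigma$ controls $\dist_R$ and that it is locally square integrable.

\begin{lemma}\label{l_local}
Let $p\in X\setminus E$. For $t$ in the disc $|t|\leq c\,\ell(p)$, let $J(t)$ be the norm of the linear holonomy from $p$ to $\Phi^t(p)$.
\begin{enumerate}
\item[(i)] There is a real line through $0$ such that $J\simeq1$ within distance $1$ of it.
\item[(ii)] Let $\widehat J$ be the maximum of $J$ on a path from $0$ to $t$ in the disc. If $\widehat J\,\dist_*(p,q)$ is less than a small constant, then $\dist_*(\Phi^t(p),\Phi^t(q))\lesssim\widehat J\,\dist_*(p,q)$.
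\end{enumerate}
\end{lemma}
\begin{proof}
This is clear when $\ell(p)$ is bounded, so let $p$ be close to a singular point. For $c$ small, Gronwall's lemma gives $\|e^{\pm tB}\|\leq\|p\|^{-1/8}$ and $\|D\Phi^t-e^{tB}\|\leq\|p\|^{1/2}$ on the ball of radius $\|p\|^{9/10}$. For $q$ in this ball, including $q=0$, we get
$$\Phi^t(q)-\Phi^t(p)=\big(\id+O(\|p\|^{1/4})\big)e^{tB}(q-p).$$
The norms $\|\cdot\|_z$ along the orbit are uniformly equivalent to $\|\cdot\|_p$. They differ from the Euclidean norm by a factor $O(\ell(p))$. Put
$$N(t):=\frac{\|e^{tB}\|_p\,\|p\|_p}{\|e^{tB}p\|_p}\cdot$$
Then $\dist_*(\Phi^t(p),\Phi^t(q))\lesssim N(t)\dist_*(p,q)$, provided that the right-hand side is small. Since the flow preserves $v$ and $|v|_*\simeq1$, we also have
$$J(t)\simeq|\det e^{tB}|\,\frac{\|p\|_p^2}{\|e^{tB}p\|_p^2}\cdot$$

If $B$ is not diagonal, $e^{-\lambda t}e^{tB}$ and its inverse are bounded for $\|\cdot\|_p$. So $N\simeq J\simeq1$ and the lemma follows. If $B$ is diagonal with eigenvalues $\lambda_1,\lambda_2$, we can assume that $|p_2|=\beta|p_1|$ with $\beta\leq1$. Putting $u:=|e^{(\lambda_2-\lambda_1)t}|$, we have
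$$N\simeq\frac{\max(1,u)}{\max(1,\beta u)}\quad\mbox{and}\quad J\simeq\frac u{\max(1,\beta u)^2}\cdot$$
For (i), take a line on which $u=1$. For (ii), we check that $N(t)\lesssim\widehat J$. If $u\leq1$, then $N\simeq J(0)$. If $1\leq u\leq1/\beta$, then $N\simeq J(t)$. If $u\geq1/\beta$, then $N\simeq1/\beta$, and the path contains a point where $u=1/\beta$, at which $J\simeq1/\beta$.
\end{proof}

The next lemma rests on Koebe's distortion theorem. See \cite{DDK} for a similar use of that theorem along leaves.

\begin{lemma}\label{l_follow}
If $\delta$ is small and $\dist_*(x,y)\leq c\delta/\sigma_\delta(x)$, then $y$ $\delta$-follows $x$ and $\sigma(y)\gtrsim\sigma_\delta(x)$.
\end{lemma}
\begin{proof}
Let $\xi\in\overline\D_{R_\delta}$. Divide $[0,\xi]$ by points $\xi_j$ into segments of Poincar\'e length $\rho$, the last one being possibly shorter. On the transversal $\T_j$ of the box centered at $\phi_x(\xi_j)$, take a linear coordinate $s$ such that $\partial/\partial s$ has norm 1 in the normal bundle at the center. Let $\widehat J_j$ be the maximum of $J_x/J_x(\xi_j)$ on $[\xi_j,\xi_{j+1}]$.

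Apply Lemma \ref{l_local}(ii) in the time chart at $\xi_j$. For a constant $c_1>0$, each $s\in\T_j$ with $\widehat J_j|s|<c_1$ is the starting point of a shadow along this segment, with error $\lesssim\widehat J_j|s|$. So the holonomy $g_j$ from $\T_j$ to $\T_{j+1}$ is holomorphic on this disc. It is injective by uniqueness of normal shadows. By Koebe's theorem, on the disc of half radius, both $|g_j(s)/s|$ and $|g_j'(s)|$ are of the form
$$\frac{J_x(\xi_{j+1})}{J_x(\xi_j)}\exp\big(O(\widehat J_j|s|)\big).$$

Let $s_0\in\T_0$ represent the plaque of $y$, and put $s_{j+1}:=g_j(s_j)$. As long as $|s_j|\leq2J_x(\xi_j)|s_0|$, we have $\widehat J_j|s_j|\lesssim c\delta e^{2r(\xi_j)/3}$. The sum of these bounds is $O(\delta^{1/6})$. So the inequality on $|s_j|$ holds for all $j$, by induction. For $c$ small, this shows that $y$ $\delta$-follows $x$. It also shows that the composition of the $g_j$ has derivative of modulus $\simeq J_x(\xi)$ at $s_0$. In the notation of Proposition \ref{p_compare}, this means $J_y(\tau(\xi))\simeq J_x(\xi)$. The second assertion follows from $r\circ\tau=r+O(1)$.
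\end{proof}

Let $m$ be the measure on $X\setminus E$ given by the product of $\omega_P$ with the area form of the normal bundle. By (P2), $dm\simeq\ell^{-2}d\vol_*$.

\begin{lemma}\label{l_area}
For $T\geq2$, we have $\int_{\{\ell\leq T\}}\sigma^2dm\lesssim\log T$.
\end{lemma}
\begin{proof}
The time chart at $\xi$ sends the strip of Lemma \ref{l_local}(i) to a subset of $\D(\xi,C)$ of Poincar\'e area $\simeq1/\ell(\phi_x(\xi))$. On this subset, $J_x\simeq J_x(\xi)$. Therefore,
$$\sigma(x)^2\lesssim\int_\D e^{-4r/3}J_x^2\,(\ell\circ\phi_x)\,\omega_P .$$
A pair $(x,\xi)$ represents a homotopy class of leafwise paths from $x$ to $y:=\phi_x(\xi)$. Reversing paths is a bijection $(x,\xi)\mapsto(y,\xi')$ with $r(\xi')=r(\xi)$. It transforms $J_x(\xi)^2\omega_P(\xi)dm(x)$ into $\omega_P(\xi')dm(y)$. Indeed, in flow boxes at $x$ and $y$, both measures are the product of the two leafwise Poincar\'e areas with the transverse area at $y$, because $J_x^2$ is the Jacobian of holonomy.

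If $\ell(x)\leq T$, then $\ell(y)\leq Te^{Cr}$ by Lemma \ref{l_metric}. By \eqref{e_volume}, the integral of $\ell\,dm$ over the set of such $y$ is $\lesssim\log T+r$. Hence
$$\int_{\{\ell\leq T\}}\sigma^2dm\lesssim\int_0^\infty e^{-4r/3}(\log T+r)\,e^rdr\lesssim\log T.\qedhere$$
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{th_upper}.}
Fix $\epsilon>0$, let $R$ be large and put $\delta:=R^{-2}e^{-R}$. By Lemma \ref{l_depth}(i), it is enough to count $(R,\epsilon)$-separated points in $\{\ell\leq1/\delta\}$. For such a point $x$, define in the flow box centered at $x$
$$W_x:=\big\{(u,s):\ |u|\leq\delta\ell(x)/2,\quad|s|\leq c\delta/\sigma_\delta(x)\big\}.$$
Lemma \ref{l_follow} applies to the point $(0,s)$, and $(u,s)$ is at Poincar\'e distance $O(\delta)$ from it. By Proposition \ref{p_compare} and \eqref{e_leaf}, we have $\dist_R(x,\cdot)\lesssim R^{-2}$ on $W_x$. So the sets $W_x$ attached to separated points are disjoint.

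The function $\sigma$ varies by a bounded factor along a plaque. Thus $\sigma\gtrsim\sigma_\delta(x)$ on $W_x$, while $m(W_x)\simeq\delta^4/\sigma_\delta(x)^2$. It follows that $\int_{W_x}\sigma^2dm\gtrsim\delta^4$. Lemma \ref{l_area} with $T=C/\delta$ now gives $M(R,\epsilon)\lesssim R^9e^{4R}$.
\hfill$\square$

\section{Exact value of the entropy}\label{s_lower}

We keep the setting of Section \ref{s_upper}. For a local generator $v$, let $\Sc_v(x)$ be the Schwarzian derivative at 0 of the time chart $G$, given by $\phi_x(G(t))=\Phi^t(x)$. It does not depend on the choice of covering map, and it is holomorphic along leaves. For a holomorphic unit $g$, the difference $\Sc_{gv}-g^2\Sc_v$ is holomorphic. So the property that all the $\Sc_v$ are holomorphic on $X\setminus E$ can be tested with any generators.

\begin{theorem}\label{th_lower}
Let $(X,\Lc,E)$ be as in Theorem \ref{th_upper}. Then $h(\Lc)=4$ in each of the following cases:
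\begin{enumerate}
\item[(i)] some function $\Sc_v$ is not holomorphic;
\item[(ii)] at some singular point, the ratio of the eigenvalues is not a positive real number;
\item[(iii)] $X=\P^2$ and the degree of the foliation is at least $2$.
\end{enumerate}
\end{theorem}

We work in a relatively compact part of a flow box, with coordinates $(u,s)$, $v=\partial/\partial u$ and $\Sc:=\Sc_v$. Near 0, let $\varphi_x$ be the first coordinate of $\phi_x$. Then $\Sc(x)=\Theta(\varphi_x)$, where $\Theta(\varphi)$ is the Schwarzian derivative of $\varphi^{-1}$ at $\varphi(0)$. This is a holomorphic function of the 3-jet of $\varphi$ at 0.

By Cauchy's formula, $\Sc$ is bounded and $|\Sc(y)-\Sc(x)|\lesssim\dist_1(x,y)$. So Lemma \ref{l_follow} and Proposition \ref{p_compare} show that $\Sc$ is continuous and that
\begin{equation}\label{e_lipschitz}
|\Sc(y)-\Sc(x)|\lesssim\sigma(x)\|y-x\|.
\end{equation}

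Fix $x$ with $\sigma(x)<\infty$; by Lemma \ref{l_area}, almost every point has this property. For $w\in T_xX$, let $\nu_w(\xi)$ be the vector at $\phi_x(\xi)$ which is $\omega_*$-orthogonal to the leaf and represents the image of $w$ by linear holonomy. It is $\C$-linear in $w$, and it vanishes when $w$ is tangent to the leaf. We call {\it variation at $x$} a pair $(w,V)$, where $V$ is a continuous function on $\overline\D$ with $\Re(\overline\xi V)=0$ on $\partial\D$, such that
$$Y:=\nu_w-V\phi_x'$$
is a holomorphic section of $\phi_x^*TX$ with $Y(0)=w$.

Variations arise as follows. Let $y_n\to x$ with $\epsilon_n:=\|y_n-x\|>0$, and assume that $(y_n-x)/\epsilon_n\to w$. By Lemma \ref{l_follow}, $y_n$ $\delta_n$-follows $x$ for $\delta_n:=C\sigma(x)\epsilon_n$. Proposition \ref{p_compare} gives maps $\psi_n=\phi_{y_n}\circ\tau_n$ and $F_n$. By Ascoli's theorem, along a subsequence, $(F_n-\id)/\epsilon_n$ converges uniformly on $\overline\D$ to a function $V$. It satisfies the boundary condition because $F_n$ preserves $\partial\D$. In local charts, $(\psi_n-\phi_x)/\epsilon_n\to\nu_w$ locally uniformly, since $\psi_n$ is a normal shadow. As $\tau_n=F_n+o(\epsilon_n)$, we obtain
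\begin{equation}\label{e_variation}
(\phi_{y_n}-\phi_x)/\epsilon_n\to\nu_w-V\phi_x'\quad\mbox{locally uniformly on }\D.
\end{equation}
So $(w,V)$ is a variation.

We say that $x$ is {\it rigid} if there is a variation with $w\neq0$ and $V=0$ on $\partial\D$.

\begin{lemma}\label{l_rigid}
If $x$ is rigid, then $\Sc$ is $\C$-differentiable at $x$.
\end{lemma}
\begin{proof}
Let $(w^0,V^0)$ be as in the definition, with section $Y^0$. If $w^0$ were tangent to the leaf, $V^0$ would be holomorphic, hence zero, and $w^0=Y^0(0)$ would vanish. So the second coordinate $w^0_2$ is not zero.

Take any sequence $y_n$ as above, with variation $(w,V)$ and section $Y$. Put $\kappa:=w_2/w_2^0$. Then $\nu_w=\kappa\nu_{w^0}$, so $Y-\kappa Y^0=K\phi_x'$ with $K:=\kappa V^0-V$. The function $K$ is holomorphic on $\D$, and $\Re(\overline\xi K)=0$ on $\partial\D$. Therefore $K$ generates a one-parameter group $M_t$ of automorphisms of $\D$. Differentiating $\Theta(\varphi_x\circ M_t)=\Sc(\phi_x(M_t(0)))$ at $t=0$, we get
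$$D\Theta(K\varphi_x')=\frac{\partial\Sc}{\partial u}(x)\,(w_1-\kappa w_1^0).$$
Here $D\Theta$ is the differential at $\varphi_x$, which is $\C$-linear. By \eqref{e_variation},
$$\frac{\Sc(y_n)-\Sc(x)}{\epsilon_n}\to D\Theta(Y_1)=\kappa\,D\Theta(Y_1^0)+\frac{\partial\Sc}{\partial u}(x)\,(w_1-\kappa w_1^0).$$
The limit is a $\C$-linear function of $w$ which does not depend on the sequence. The lemma follows.
\end{proof}

\begin{lemma}\label{l_nonrigid}
If $x$ is not rigid, there is $\epsilon>0$ such that, for all $R>0$, the inequality $\dist_R(x,y)\leq\epsilon$ implies $\|y-x\|\leq\epsilon^{-1}e^{-R}$.
\end{lemma}
\begin{proof}
Otherwise, there are $y_n$ and $R_n$ with $\dist_{R_n}(x,y_n)\leq1/n$ and $\epsilon_n:=\|y_n-x\|>ne^{-R_n}$. Then $y_n\to x$, and a subsequence gives a variation $(w,V)$ with $\|w\|=1$. Choose $\theta_n$ such that $\dist_X(\phi_x(\xi),\phi_{y_n}(e^{i\theta_n}\xi))\leq2/n$ on $\D_{R_n}$.

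Consider a path from 0 to a point $\zeta\in\partial\D$ as in Lemma \ref{l_depth}(ii). Its image by $\phi_x$ lies in a compact subset of $X\setminus E$. Let $\Gamma_n$ be its initial part, up to the first point $\xi_n$ with $1-|\xi_n|=\epsilon_n$. For $n$ large, $\Gamma_n$ is contained in both $\D_{R_n}$ and $\D_{R_{\delta_n}}$. So, on $\Gamma_n$, the points $\phi_{y_n}(\tau_n(\xi))$ and $\phi_{y_n}(e^{i\theta_n}\xi)$ are uniformly $o(1)$-close to $\phi_x(\xi)$.

Put $d_n(\xi):=\dist_P(\tau_n(\xi),e^{i\theta_n}\xi)$. On plaques near the above compact set, $\dist_P$ and $\dist_X$ are comparable. So there is $d_*>0$ such that $d_n=o(1)$ uniformly on the part of $\Gamma_n$ where $d_n\leq d_*$. Since $d_n$ is continuous and $d_n(0)\to0$, we deduce that $d_n=o(1)$ on all of $\Gamma_n$. At $\xi_n$, this gives $F_n(\xi_n)-e^{i\theta_n}\xi_n=o(\epsilon_n)$. As $\xi_n\to\zeta$, we obtain
$$(e^{i\theta_n}-1)/\epsilon_n\to V(\zeta)/\zeta .$$
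The left-hand side does not depend on $\zeta$, which ranges over a dense subset of $\partial\D$. Hence $V(\xi)=i\theta\xi$ on $\partial\D$ for some real constant $\theta$. The variation $(w,V-i\theta\xi)$ then shows that $x$ is rigid, a contradiction.
\end{proof}

\noindent
{\bf End of the proof of Theorem \ref{th_lower}.}
(i) By Theorem \ref{th_upper}, it is enough to prove that $\Sc$ is holomorphic when $h(\Lc)<4$. Suppose that the non-rigid points have positive outer Lebesgue measure. Then Lemma \ref{l_nonrigid} holds with the same $\epsilon$ on a set $H$ of positive outer measure. Take a maximal $(R,\epsilon)$-separated subset of $H$. The Euclidean balls of radius $\epsilon^{-1}e^{-R}$ centered at its points cover $H$. Hence $M(R,\epsilon)\gtrsim e^{4R}$, which contradicts $h(\Lc)<4$.

So almost every point is rigid. By Lemma \ref{l_rigid}, $\Sc$ is $\C$-differentiable almost everywhere. By \eqref{e_lipschitz} and Lemma \ref{l_area}, its difference quotients are dominated by a locally integrable function. Therefore $\overline\partial\Sc=0$ in the sense of distributions. Being continuous, $\Sc$ is holomorphic.

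\medskip

(ii) At the given singular point, there are two smooth transverse separatrices by the Briot--Bouquet theorem. So we can choose coordinates in which
$$v=\sum_{j=1}^2z_j\big(\lambda_j+O(\|z\|)\big)\frac{\partial}{\partial z_j}\cdot$$
By (i), it is enough to show that $\Sc_v$ is not holomorphic near this point. Suppose that it is. Cauchy's estimates for time charts give $|\Sc_v|\lesssim\ell^{-2}$. So $\Sc_v$ extends holomorphically and vanishes at 0, and hence $|\Sc_v|\lesssim\|z\|$.

Put $\varrho:=1/|v|_P$. We have $\varrho\simeq\ell$ by Lemma \ref{l_metric}. Along an orbit, $\varrho=(1-|G|^2)/(2|G'|)$, which gives
$$\frac{\partial^2\varrho}{\partial t^2}=-\frac12\Sc_v\,\varrho .$$
Let $x_T:=(e^{-T},e^{-T})$, $\ell_\infty(t):=\min_j(1-\Re(\lambda_jt))$ and $\Pi:=\{\ell_\infty>0\}$. Integrate the equations for $\log z_j$ along segments starting at 0. We see that, as $T\to\infty$, the point $\Phi^{Tt}(x_T)$ is defined for $t$ in any compact subset of $\Pi$, and that $T^{-1}\ell(\Phi^{Tt}(x_T))\to\ell_\infty(t)$ uniformly there.

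Let $\varrho_\infty$ be a weak limit on $\Pi$ of the functions $T^{-1}\varrho(\Phi^{Tt}(x_T))$. It is real and comparable to $\ell_\infty$. It satisfies $\partial^2\varrho_\infty/\partial t^2=0$, because $\Sc_v$ is exponentially small in $T$. So
$$\varrho_\infty(t)=c_2|t|^2+\Re(c_1t)+c_0$$
for some constants which are not all zero. This function vanishes on $\partial\Pi$, so $\partial\Pi$ lies in a line or a circle. But since $\lambda_1/\lambda_2$ is not a positive real number, $\Pi$ is a strip or a sector of angle less than $\pi$. This is a contradiction.

\medskip

(iii) A foliation of degree $d$ on $\P^2$ with non-degenerate singularities has $d^2+d+1$ singular points. By the Baum--Bott formula \cite{Brunella},
$$\sum_E\frac{(\lambda_1+\lambda_2)^2}{\lambda_1\lambda_2}=(d+2)^2 .$$
A point where $\lambda_1/\lambda_2>0$ contributes at least 4, and $4(d^2+d+1)>(d+2)^2$. So (ii) applies.
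\hfill$\square$

\bigskip

We close with two questions that our methods do not answer.

\begin{problem}\rm
In Theorem \ref{th_finite}, is $h(\Lc)\leq2k$ when $X$ is K\"ahler of dimension $k$? Is $h(\Lc)=2k$ for a generic foliation on $\P^k$?
\end{problem}

For $k\geq3$, the change of variables in Lemma \ref{l_area} controls only the determinant of holonomy, and not its norm.

\begin{problem}\rm
Do Theorems \ref{th_finite} and \ref{th_upper} hold for arbitrary isolated singularities?
\end{problem}

\small
\begin{thebibliography}{99}

\bibitem{Ahlfors}
Ahlfors L.V., {\it Lectures on quasiconformal mappings}, second edition, Amer. Math. Soc., 2006.

\bibitem{Bacher1}
Bacher F., Poincar\'e metric of holomorphic foliations with non-degenerate singularities, arXiv:2206.08431.

\bibitem{Bacher2}
Bacher F., Finiteness of hyperbolic entropy for holomorphic foliations with non-degenerate singularities, arXiv:2311.17236.

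\bibitem{Bacher3}
Bacher F., Hyperbolic entropy for harmonic measures on singular holomorphic foliations, arXiv:2406.09793.

\bibitem{Bacher4}
Bacher F., Hyperbolic foliated entropy of suspensions, arXiv:2512.09528.

\bibitem{Brunella}
Brunella M., {\it Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem{CMLN}
Canille Martins J.C., Lins Neto A., Hermitian metrics inducing the Poincar\'e metric, in the leaves of a singular holomorphic foliation by curves, {\it Trans. Amer. Math. Soc.} {\bf 356} (2004).

\bibitem{DDK}
Deroin B., Dupont C., Kleptsyn V., The dimension of harmonic currents on foliated complex surfaces, arXiv:2503.09152.

\bibitem{DG}
Deroin B., Guillot A., Uniformizable foliated projective structures along singular foliations, arXiv:2501.04626.

\bibitem{DNS1}
Dinh T.-C., Nguy\^en V.-A., Sibony N., Entropy for hyperbolic Riemann surface laminations I, arXiv:1105.2307.

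\bibitem{DNS2}
Dinh T.-C., Nguy\^en V.-A., Sibony N., Entropy for hyperbolic Riemann surface laminations II, arXiv:1109.4489.

\bibitem{Glutsyuk}
Glutsyuk A.A., Hyperbolicity of the leaves of a generic one-dimensional holomorphic foliation on a nonsingular projective algebraic variety, {\it Proc. Steklov Inst. Math.} {\bf 213} (1996).

\bibitem{Neto}
Lins Neto A., Uniformization and the Poincar\'e metric on the leaves of a foliation by curves, {\it Bol. Soc. Brasil. Mat.} {\bf 31} (2000).

\bibitem{PR}
Pollack R., Roy M.-F., On the number of cells defined by a set of polynomials, {\it C. R. Acad. Sci. Paris S\'er. I} {\bf 316} (1993).

\bibitem{Warren}
Warren H.E., Lower bounds for approximation by nonlinear manifolds, {\it Trans. Amer. Math. Soc.} {\bf 133} (1968).

\bibitem{Yomdin}
Yomdin Y., Volume growth and entropy, {\it Israel J. Math.} {\bf 57} (1987).

\end{thebibliography}

\end{document}
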